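\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Analyticity off a countable set]{Real analyticity off a countable set for non-linear subelliptic equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth solution of any real analytic, non-linear sum of squares in the plane which satisfies H\"ormander's condition is real analytic, except possibly at the countably many strict local maxima of the step. We prove this, and its counterpart for all fully non-linear degenerate elliptic equations of finite type in the plane, with no assumption on the set where ellipticity fails.
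\end{abstract}
\maketitle

\section{Introduction}

Our subject is the analyticity of smooth solutions of
\begin{equation}\label{sos}
\sum_{j=1}^qX_j^2u=f(z,u,X_1u,\dots,X_qu),\qquad X_j=\sum_{i=1}^n\xi_j^i(z,u)D_i .
\end{equation}
Here $D_i=\p/\p z_i$, and $f$ and the $\xi_j^i$ are real analytic. Tartakoff and Zanghirati \cite{TZ} proved analyticity for the three vector fields
\begin{equation}\label{model}
\p_x,\qquad x^r\p_t,\qquad x^r\tilde h(x,t,u)\p_t
\end{equation}
in $\R^2$. In that model the place and the order of the degeneracy are known in advance. In general both are decided by $u$. The equation then degenerates on the zero set of a function which is only known to be smooth. {\em A priori} this could be a non-analytic curve or a Cantor set, with the order varying from point to point.

We treat all equations (\ref{sos}) in the plane under H\"ormander's condition alone. More generally we consider
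\begin{equation}\label{F}
F(z,u,Du,D^2u)=0,\qquad z\in\Omega\subset\R^n .
\end{equation}
Throughout, $F$ is real valued and real analytic, and $u$ is a real $C^\infty$ solution. We write $L=\sum a^{ij}(z)D_iD_j+\cdots$ for the linearization of (\ref{F}) at $u$. We regard $a=(a^{ij})$ as a symmetric bilinear form on covectors, and {\em we always assume that $a\ge0$}.

\section{Results}

Let $n=2$ and $a(p)\ne0$. Near $p$ choose a smooth function $x$ with $a(\dd x,\dd x)>0$, and a first integral $t$ of the vector field $a(\dd x,\cdot)$ with $\dd t\neq0$. In the coordinates $(x,t)$,
\begin{equation}\label{normal}
L=e\,(\p_x^2+k\,\p_t^2+g\,\p_t+g_1\p_x+g_0),\qquad e>0,\quad k\ge0 .
\end{equation}
Let $\operatorname{ord}_p$ denote the order of vanishing at $p$ along the line $t=t(p)$, and put
$$r(p)=\tfrac12\operatorname{ord}_pk,\qquad l(p)=\min\{r(p)-1,\ \operatorname{ord}_pg\}.$$
These numbers do not depend on the choices made (Section \ref{plane}). We call $p$ a point of {\em finite type} if $a(p)\ne0$ and $r(p)<\infty$.

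\begin{theorem}\label{T1}
Let $n=2$ and let every point of $\Omega$ be of finite type. Then $u$ is real analytic near every point which is not a strict local maximum of $r+l$. In particular, $u$ is real analytic outside a relatively closed, at most countable set. Near every point $p$, it belongs to the Gevrey class $G^{r(p)+1}$.
\end{theorem}

For (\ref{sos}), substitute $u$ into the $X_j$. The {\em step} at $p$ is the least number $N$ such that the brackets of length at most $N$ of the resulting smooth vector fields span the tangent space at $p$.

\begin{corollary}\label{C1}
Let $u$ be a smooth solution of (\ref{sos}) in an open subset of the plane, with finite step at each point. Then $u$ is real analytic near every point which is not a strict local maximum of the step.
\end{corollary}

For (\ref{model}) the step is $r+1$ on the line $x=0$ and $1$ elsewhere, so we recover the theorem of \cite{TZ}. In Section \ref{sharp} we show that singularities do occur at the excluded points, that the Gevrey exponent is optimal, and that $l$ cannot be omitted. We do not know whether the singular set is always discrete.

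Theorem \ref{T1} comes from two results which hold in every dimension. Let $(x,t)\in\R^{n_1}\times\R^{n_2}$ with $n_1,n_2\geq 1$, and fix integers $r\ge1$ and $0\le l\le r-1$. Let $\cQ$ be the finite set of operators
\begin{gather*}
\p_x^\nu\quad(|\nu|\le2),\qquad x^\nu\p_{t_j}\quad(|\nu|=l),\\
x^\nu\p_{x_i}\p_{t_j}\quad(|\nu|=r),\qquad x^\nu\p_{t_i}\p_{t_j}\quad(|\nu|=2r).
\end{gather*}
Consider $\cG=\sum_{Q\in\cQ}c_QQ$, with $c_Q$ real and smooth near $0$. Let $a_0(x;\xi,\tau)$ be the principal quadratic form of $\sum c_Q(0)Q$, and let $\beta_0(x)\cdot\p_t$ be the $\p_t$ component of its first order part. We say that $\cG$ is of {\em Grushin type} if
\begin{itemize}
\item[(G1)] $a_0(x;\xi,\tau)\ge c\,(|\xi|^2+|x|^{2r}|\tau|^2)$ for some $c>0$, and
\item[(G2)] either $l=r-1$, or else $n_2=1$ and $\beta_0(x)\ne0$ for $x\ne0$.
\end{itemize}
A function is {\em flat} at a point if it vanishes there to infinite order.

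\begin{theorem}\label{T2}
Suppose that, in some smooth coordinates centered at $p$, the operator $L$ is the sum of an operator of Grushin type and one whose coefficients are flat at $p$. Then $u$ is real analytic near $p$.
\end{theorem}

\begin{theorem}\label{T3}
Suppose that for some $\sigma\ge1$ and some neighborhood $U$ of $p$,
\begin{equation}\label{sub}
\|v\|_{H^{1/\sigma}}^2\le C\int\bigl(a(\dd v,\dd v)+v^2\bigr)\,dz,\qquad v\in C_0^\infty(U;\R).
\end{equation}
Then $u\in G^\sigma$ near $p$.
\end{theorem}

Apart from $a\geq0$, the hypothesis of Theorem \ref{T2} involves only the Taylor series of $u$ at one point. That $L$ degenerates along a submanifold is part of the conclusion, and this is what yields Theorem \ref{T1}. In the linear case of Corollary \ref{C1}, a degenerate point which is not a strict local maximum lies on an analytic curve of constant step. One is then in the setting of Grushin \cite{Gr} and Okaji \cite{Ok}; see \cite{Tr} for the conjectured general picture and \cite{BM} for recent work in two variables. In the non-linear case no such curve is available beforehand.

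Besides \cite{TZ}, the closest non-linear results known to us are those of Tri \cite{Tri} on semilinear Grushin equations in the plane, of Derridj and Tartakoff \cite{DT} on global analyticity, of Koch, Petrosyan and Shi \cite{KPS} on a fully non-linear equation arising in the Signorini problem, and of Huang and L\"u \cite{HL} on a Monge--Amp\`ere equation which degenerates at the boundary. In these works the degeneracy is given by a fixed analytic structure, possibly after an explicit change of variables. Theorem \ref{T3} is a fully non-linear version of a theorem of Derridj and Zuily \cite{DZ}. For a class of Monge--Amp\`ere equations in the plane it is due to Chen, Li and Xu \cite{CLX}.

Several of our tools are borrowed. The use of a maximal estimate to control powers of $\p_t$ is as in \cite{TZ}, and nested domains and majorants are classical \cite{Fr}. Section \ref{lin} adapts Bony's paraproduct \cite{Bo} and Alinhac's good unknown \cite{Al} to Taylor coefficients; for a Gevrey paradifferential calculus see \cite{CR}. The propagation of flatness in Section \ref{ind} is an argument of the kind used by Bang \cite{Ba} for quasi-analytic classes.

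\section{The a priori estimate and the choice of coordinates}

Norms without subscripts are $L^2$ norms. The first proposition is of a known kind (cf.\ \cite{Gr,RS}); we include a proof.

\begin{proposition}\label{Pmax}
If $\cG$ is of Grushin type, there is a neighborhood $U$ of $0$ such that
\begin{equation}\label{max}
\sum_{Q\in\cQ}\|Qv\|\le C\|\cG v\|,\qquad v\in C_0^\infty(U).
\end{equation}
\end{proposition}

\begin{proof}
Put $\cG_0=\operatorname{div}(a_0(x)\nabla)+\beta(x)\cdot\p_t$. If $l<r-1$ we take $\beta=\beta_0$. If $l=r-1$ we choose $\beta$ so that the first order part of $\cG_0$ is $\beta_0\cdot\p_t$. In both cases $\beta$ is real and homogeneous of degree $l$. By continuity of the $c_Q$ and Poincar\'e's inequality in $x$, the quantity $\|v\|+\|(\cG-\cG_0)v\|$ is at most an arbitrarily small multiple of $\sum\|Qv\|$ when $U$ is small. So it suffices to bound $\sum\|Qv\|$ by $C(\|\cG_0v\|+\|v\|)$.

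Take the Fourier transform in $t$. For $|\tau|\le1$ the bound follows from ellipticity in $x$. For $|\tau|\ge1$, take $|\tau|^{1/(l+2)}x$ as the new variable $x$, and set
$$\omega=\tau/|\tau|,\qquad\kappa=|\tau|^{1-\frac{r+1}{l+2}}\le1,\qquad \mu=\bigl(\langle x\rangle^l+\kappa^2\langle x\rangle^{2r}\bigr)^{1/2}.$$
Then $\cG_0$ becomes $|\tau|^{2/(l+2)}P$, where
$$P=\nabla_\kappa\cdot a_0\nabla_\kappa+i\beta\cdot\omega,\qquad \nabla_\kappa=(\p_x,i\kappa\omega).$$
It remains to prove, uniformly in $\kappa$ and $\omega$, that
\begin{equation}\label{scaled}
\|\p_x^2\phi\|+\|\mu\p_x\phi\|+\|\mu^2\phi\|\le C\|P\phi\|,\qquad\phi\in C_0^\infty(\R^{n_1}).
\end{equation}
We first claim that
\begin{equation}\label{coer}
\|\p_x\phi\|^2+\|\mu\phi\|^2\le CS,\qquad S=\int|P\phi||\phi| .
\end{equation}
The real part of $(P\phi,\phi)$ gives $\|\p_x\phi\|^2+\kappa^2\||x|^r\phi\|^2\le CS$. Also $\|\phi\|^2\le C\|\p_x\phi\|^2+C\int_{|x|>1}|\phi|^2$. If $l=r-1$, then $\kappa=1$ and (\ref{coer}) follows. Otherwise let $\theta=\omega\beta\langle x\rangle^{-l}$, which is bounded and has bounded gradient. By (G2), the imaginary part of $(P\phi,\theta\phi)$ gives
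$$\int_{|x|>1}|x|^l|\phi|^2\le C\bigl(S+S^{1/2}\|\phi\|\bigr),$$
and (\ref{coer}) follows again.

In particular $\|\p_x\phi\|+\|\mu\phi\|\le C\|P\phi\|$. The first two derivatives of $\mu$ are $O(\mu)$, so $|[P,\mu]\phi|\le C(\mu|\p_x\phi|+\mu^2|\phi|)$. Applying (\ref{coer}) to $\mu\phi$ we get
$$\|\p_x(\mu\phi)\|^2+\|\mu^2\phi\|^2\le C\|P\phi\|\,\|\mu^2\phi\| .$$
This bounds the last two terms on the left of (\ref{scaled}). The first is then bounded by ellipticity in $x$.
\end{proof}

Let $\cA$ be the algebra of germs at $p$ of the form $\Phi(z,(D^\alpha u(z))_{|\alpha|\le N})$, where $N$ is arbitrary and $\Phi$ is real analytic near the value of its argument at $p$. It contains the coefficients of $L$, and it is stable under the $D_i$ and under composition with analytic functions. We shall choose the coordinates in $\cA$, so that their regularity is tied to that of $u$.

\begin{proposition}\label{Pcoord}
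Under the hypothesis of Theorem \ref{T2}, (\ref{sub}) holds for some $\sigma$. Moreover there are coordinates $y=(x,t)$, centered at $p$ and with components in $\cA$, in which
\begin{equation}\label{split}
L=\cG+\sum_iE_i(t)P_i,\qquad\cG=\sum_{Q\in\cQ} c_QQ .
\end{equation}
Here $\cG$ is of Grushin type, and the $P_i$ are finitely many operators $x^\nu\p_y^\gamma$ with $|\gamma|\le2$. Each $E_i$ is flat at $0$ and equals $f(0,t)$ for some $f\in\cA$. Each $c_Q$ either belongs to $\cA$ or has the form $\int_0^1(1-\theta)^jf(\theta x,t)\,d\theta$ with $f\in\cA$.
\end{proposition}

\begin{proof}
Let $(x,t)$ be the given smooth coordinates. Let $I$ be the ideal generated by the $x_i$ in the ring of formal power series at $p$. We write $f\in I^j$ when the Taylor series of $f$ lies in $I^j$. With $L_0=L-L1$, the hypothesis consists of (G1), (G2) and
\begin{equation}\label{formal}
a(\dd x_i,\dd t_j)\in I^r,\qquad a(\dd t_i,\dd t_j)\in I^{2r},\qquad L_0t_j\in I^l .
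\end{equation}
Let $\ell_1,\dots,\ell_n$ be the affine functions of $z$ which agree with $(x,t)$ to first order at $p$. The vector fields $V_i=a(\dd\ell_i,\cdot)$ have coefficients in $\cA$, and $V_it_j\in I^r$. At $p$, those with $i\le n_1$ form a basis of the $x$-space. Put $N=2rn_2$. The function $\Delta=\det(a^{ij})\in\cA$ lies in $I^N$. The part of its Taylor series of degree $N$ is a positive multiple of $\det a_0(x)$, which is positive for $x\ne0$.

The fields $\Delta D_j$ are combinations of $V_1,\dots,V_n$ with smooth coefficients, and $(\operatorname{ad}V_1)^N(\Delta D_j)$ is a non-zero multiple of $D_j$ at $p$. Thus the $V_i$ satisfy H\"ormander's condition. Since $|V_iv|^2\le Ca(\dd v,\dd v)$, the inequality $\|v\|_{H^{1/\sigma}}\le C(\sum\|V_iv\|+\|v\|)$ of \cite{Ho} gives (\ref{sub}) for some $\sigma$.

The functions $V_{i_1}\cdots V_{i_{N-1}}\Delta$, with all indices at most $n_1$, lie in $\cA$ and in $I$. Their differentials at $p$ span the same space as the $\dd x_i$. Otherwise some directional derivative of $\det a_0$ would vanish identically, contradicting positivity. Choose $n_1$ of them, $x_1',\dots,x'_{n_1}$, with independent differentials. They generate $I$.

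Replace $V_1,\dots,V_{n_1}$ by combinations of them, with coefficients in $\cA$, such that $V_ix'_j=\delta_{ij}$. Put
$$Z=\sum_{i\le n_1}x'_iV_i,\qquad t'_j=\prod_{i=1}^r\Bigl(1-\frac Zi\Bigr)\ell_{n_1+j}\in\cA .$$
In the coordinates $(x',t)$, the field $Z$ acts modulo $I^{r+1}$ as $x'\cdot\p_{x'}$. Hence $t'\equiv\psi(t)$ modulo $I^{r+1}$, where $\psi(0)=0$ and $\psi'(0)$ is the identity. It follows that (\ref{formal}) holds for $(x',t')$, and that $L_0t'\equiv\psi'(t)L_0t$ modulo $I^{r-1}$. So (G2) persists. The form $a_0$ is transformed by a map $(x,t)\mapsto(Bx,t+\pi(x))$, with $B$ invertible and $\pi$ a homogeneous polynomial of degree $r+1$. Such maps preserve (G1).

Rename $(x',t')$ as $(x,t)$. The derivatives in these coordinates preserve $\cA$, so the coefficients of $L$ still lie in $\cA$. Now apply Taylor's formula in $x$ to the coefficients (\ref{formal}), with integral remainders of orders $r$, $2r$ and $l$ respectively. This gives (\ref{split}).
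\end{proof}

\section{The general scheme}

We shall bound the derivatives of $Y=(z,u)$ with respect to $y$, by induction on their order. There are two obstacles. First, $y$ depends on many derivatives of $u$, so a direct approach loses derivatives. We avoid this by estimating a corrected family of derivatives $W^\alpha$, which solves a linear equation up to very small errors. Secondly, (\ref{max}) does not control the terms $E_iP_i$. We shall show that the bounds of order about $\sqrt m$, together with flatness, make the $E_i$ too small to matter at order $m$.

This section and the next serve both Theorem \ref{T2} and Theorem \ref{T3}. Fix $\sigma\ge1$ and any coordinates $y=(x,t)$, centered at $p$, with components in $\cA$. We allow $x$ to be absent. From now on $\p=\p_y$, and $\alpha'$ denotes the $x$-part of a multi-index $\alpha$. By the chain rule, every element of $\cA$ is an analytic function of finitely many $\p^\gamma Y$.

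The parameters are a small $\rho>0$, a large integer $s$, and numbers $A\ge1$ and $0<\eps\le1$. For $0<b\le\rho$ let
$$\cU_b=\{|x|<\rho+b,\ |t|<b\},\qquad\|v\|_{(b)}=\|v\|_{L^2(\cU_b)} .$$
An {\em array} is a family $V=(V^\alpha)_{\alpha\in\mathbb N^n}$ of smooth functions on a neighborhood of $0$. The basic example is $Jf=(\p^\alpha f)_\alpha$. Derivatives act on arrays entry by entry. For $0<d<b$ put
$$|V|_{j,d}=\Bigl(\frac{d^j}{A^jj!}\Bigr)^\sigma\max_{|\alpha|=j}\eps^{|\alpha'|}\sup_{\cU_{b-d}}|V^\alpha| .$$
Define $\|V\|_{j,d}$ in the same way, with the norm of $L^2(\cU_{b-d})$. We omit $d$ when it is clear. We multiply arrays as formal series $\sum V^\alpha\zeta^\alpha/\alpha!$, so that $J(fg)=Jf\,Jg$. Since $\sum_{|\beta|=j}\binom\alpha\beta=\binom{|\alpha|}j$, we have
\begin{equation}\label{prod}
|UV|_m\le\sum_{j=0}^m\binom mj^{1-\sigma}|U|_j|V|_{m-j}.
\end{equation}
The same holds with $L^2$ norms on $UV$ and $V$, and for any part of the Leibniz sum.

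The inductive hypothesis is
$$H_m(b):\qquad|JY|_{j,d}\le(d/j)^{5s}\quad\text{for }5s<j\le3m/4,\ \ 0<d<b .$$
It remains true when $m$ or $b$ is decreased. We say that an assertion holds {\em under $H_m$} if the following is true. For $\rho$ small enough and $s$ large enough, and for all $A$ and $\eps$, there are $C$, $m_1$ and $b_1>0$ such that the assertion holds whenever $m\ge m_1$, $0<d<b\le b_1$ and $H_m(b)$ is satisfied.

Each of our two inductions uses only finitely many such assertions, from a list which does not depend on the parameters. So $\rho$ and $s$ are fixed first. Then we choose $A$ and $\eps$, then the starting order $m_0$, and last the size of $b$. Constants $C$ never depend on $m$, $m_0$, $b$ or $d$. Constants $C_0$ are also independent of $A$ and $\eps$.

At order $m$ we use the notation
$$\lambda=m/d,\qquad d'=d-d/m,\qquad M_j(d)=\bigl(A^jj!\,d^{-j}\bigr)^\sigma(d/j)^{6s}.$$
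For $j>6s$ the function $M_j$ is decreasing. For large $m$,
\begin{equation}\label{M}
M_{m-i}(d')\le C_0(A\lambda)^{-\sigma i}M_m(d),\qquad i=0,1,2 .
\end{equation}
The localizing function $\chi=\chi_1(x)\chi_2(t)\in C_0^\infty(\cU_{b-d'})$ equals $1$ on $\cU_{b-d}$, and satisfies $0\le\chi\le1$ and $|\p^\gamma\chi|\le C_0\lambda^{|\gamma|}$ for $|\gamma|\le2$.

\section{Linearizing the high derivatives}\label{lin}

For $f\in\cA$ and an array $V$ define
$$(T_fV)^\alpha=\sum_{\beta\le\alpha,\ |\beta|<|\alpha|/2}\binom\alpha\beta\,\p^\beta f\;V^{\alpha-\beta}.$$
Then $\p_iT_f=T_f\p_i+T_{\p_if}$. Let $\cV$ be the span of the arrays $T_{f_1}\cdots T_{f_k}Jf$, with $k\ge0$ and $f,f_i\in\cA$. Call an array $R$ {\em negligible}, and write $R\equiv0$, if for each $\gamma$
$$|\p^\gamma R|_m\le C(d/m)^{7s}\quad\text{under }H_m .$$
Since $H_m$ implies $H_j$ for $j\le m$, the same bound then holds for $|\p^\gamma R|_j$ and $\|\p^\gamma R\|_j$ when $m/4\le j\le m$. Finally put
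$$w_0=1,\qquad w_j=d^{\min(j,4s)}j^{-4s}\quad(j\ge1),$$
so that $\sum_{j\ge1}w_j\le2d$.

\begin{proposition}\label{Pcalc}
Let $V\in\cV$ and $f,g\in\cA$.
\begin{itemize}
\item[(a)] Under $H_m$ we have $|V|_j\le Cw_j$ for $0\le j\le2m/3$.
\item[(b)] The operators $\p_i$ and $T_f$ preserve negligible arrays.
\item[(c)] $T_fT_gV\equiv T_{fg}V$.
\item[(d)] If $\mathbf f=(f_1,\dots,f_N)\in\cA^N$ and $\Phi$ is analytic near $\mathbf f(p)$, then $J\Phi(\mathbf f)\equiv\sum_iT_{\Phi_i(\mathbf f)}Jf_i$, where the $\Phi_i$ are the partial derivatives of $\Phi$.
\item[(e)] For each $\gamma$, the array $\alpha\mapsto\p^\gamma(T_fJg)^\alpha-(T_fJg)^{\alpha+\gamma}$ is negligible.
\end{itemize}
\end{proposition}

\begin{proof}
We have $\sum_{0<i<j}i^{-4s}(j-i)^{-4s}\le Cj^{-4s}$. Hence the sum of $w_{i_1}\cdots w_{i_k}$ over positive $i_1,\dots,i_k$ with sum $j$ is at most $C^kd^{(k-4s)_+}w_j$. So for any fixed $C_1$ and small $b$,
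\begin{equation}\label{conv}
\sum_{k\ge1}C_1^k\sum_{i_1+\dots+i_k=j}w_{i_1}\cdots w_{i_k}\le Cw_j,\qquad\sum_{i=0}^jw_iw_{j-i}\le Cw_j .
\end{equation}
For large $m$ we also have
\begin{equation}\label{bal}
\sum_{m/4\le j\le3m/4}w_jw_{m-j}\le Cm(d/m)^{8s}\le C(d/m)^{7s}.
\end{equation}

(a) First let $V=J\p^\gamma Y$. For $j\le5s$, smoothness gives $|V|_j\le Cd^{\sigma j}\le Cw_j$. For $5s<j\le2m/3$, $m$ large and $s\ge\sigma|\gamma|$, we have
$$|V|_j\le C(j/d)^{\sigma|\gamma|}|JY|_{j+|\gamma|}\le Cw_j .$$
Next, let $J_+\mathbf f$ be $J\mathbf f$ without its term of degree $0$. Then
\begin{equation}\label{comp}
J\Phi(\mathbf f)=\sum_\nu\frac{\Phi^{(\nu)}(\mathbf f)}{\nu!}(J_+\mathbf f)^\nu,\qquad\sum_{|\nu|=k}\frac{|\Phi^{(\nu)}(\mathbf f)|}{\nu!}\le C^{k+1}.
\end{equation}
By (\ref{prod}) and (\ref{conv}), (a) follows for every $Jf$ with $f\in\cA$, and then for all of $\cV$.

(b) This follows from (a) and (\ref{prod}).

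(c) At order $m$, the difference consists of those terms of the product $Jf\,Jg\,V$ in which the degrees $i,i'$ of the first two factors satisfy $i<m/2$, $i'<(m-i)/2$ and $i+i'\ge m/2$. All three degrees are then at most $m/2$, and $m/2\le i+i'<3m/4$. The bound follows from (a), (\ref{conv}) and (\ref{bal}). Derivatives of the difference are sums of differences of the same form.

(d) Write $J_+\mathbf f=\mathbf f^\flat+\mathbf f^\sharp$, where $\mathbf f^\sharp$ contains the degrees greater than $m/2$. Terms quadratic in $\mathbf f^\sharp$ have degree greater than $m$. Hence, up to degree $m$,
$$J\Phi(\mathbf f)=\Phi(\mathbf f+\mathbf f^\flat)+\sum_iJ\Phi_i(\mathbf f)\,f_i^\sharp .$$
In degree $m$ the last sum equals $\sum T_{\Phi_i(\mathbf f)}Jf_i$. Expanding as in (\ref{comp}), we bound $|\Phi(\mathbf f+\mathbf f^\flat)|_m$ by $\sum_kC^k\sum w_{i_1}\cdots w_{i_k}$, where the indices lie in $[1,m/2]$ and have sum $m$. Cut each product at the first partial sum of the indices which reaches $m/4$. This partial sum is less than $3m/4$, so (\ref{conv}) and (\ref{bal}) give the bound. Finally, $\p^\gamma\Phi(\mathbf f+\mathbf f^\flat)$ has the same form as $\Phi(\mathbf f+\mathbf f^\flat)$, with another $\Phi$ and with $\mathbf f$ enlarged by its derivatives.

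(e) We use $\binom{\alpha+\gamma}\mu=\sum_{\beta+\nu=\mu}\binom\alpha\beta\binom\gamma\nu$. For $|\alpha|=m$, both expressions are sums of the terms
$$\binom\alpha\beta\binom\gamma\nu\,\p^{\beta+\nu}f\;\p^{\alpha-\beta+\gamma-\nu}g .$$
The first is taken over $|\beta|<m/2$ and the second over $|\beta+\nu|<(m+|\gamma|)/2$. Only terms with $\bigl||\beta|-m/2\bigr|\le|\gamma|$ survive in the difference, and (a) and (\ref{bal}) apply.
\end{proof}

For $P=\sum f_\gamma\p^\gamma$ with $f_\gamma\in\cA$, put $T_P=\sum T_{f_\gamma}\p^\gamma$. By (b) and (c) we have $T_PT_{P'}V\equiv T_{PP'}V$ for $V\in\cV$. The operators $D_k$ and $L$, written in the coordinates $y$, are of this kind. Define
$$J^\circ f=Jf-\sum_kT_{D_kf}Jz_k,\qquad W=J^\circ u .$$
By (e), the array $\alpha\mapsto\p^\gamma W^\alpha-W^{\alpha+\gamma}$ is negligible. Hence under $H_m$, for $m/4\le j\le m$,
\begin{equation}\label{shift}
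\|\p^\gamma W\|_j\le C\lambda^{\sigma|\gamma|}\|W\|_{j+|\gamma|}+C(d/m)^{7s}.
\end{equation}

\begin{proposition}\label{Pgood}
We have $T_LW\equiv0$. For each component $f$ of $Y$ there is a differential operator $P$, with coefficients in $\cA$, such that $Jf\equiv T_PW$.
\end{proposition}

\begin{proof}
We compute in $\cV$ modulo negligible arrays, and write $g\cdot V$ for $T_gV$. By (c) this is an $\cA$-module structure. Applying (d) to $\p_if=\sum_k(\p_iz_k)D_kf$ gives
$$\p_iJf\equiv\sum_k\bigl(\p_iz_k\cdot JD_kf+D_kf\cdot\p_iJz_k\bigr).$$
Therefore
$$\p_iJ^\circ f\equiv\sum_k\p_iz_k\cdot JD_kf-\sum_j\p_iD_jf\cdot Jz_j\equiv\sum_k\p_iz_k\cdot J^\circ D_kf .$$
Inverting the matrix $(\p_iz_k)$, we find $J^\circ D_kf\equiv T_{D_k}J^\circ f$.

By (c) and (d), $J^\circ$ also obeys the chain rule (d), and $J^\circ z_k\equiv0$. So if $f=\Phi(z,(D^\alpha u))$, then $J^\circ f\equiv T_PW$, where $P$ is the linearization of $\Phi$ at $u$. The choice $\Phi=F$ gives $T_LW\equiv0$.

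Now take $f=y_i$. Since $Jy_i\equiv0$, we find that $\sum_kD_ky_i\cdot Jz_k$ has the form $T_PW$. Inverting $(D_ky_i)$, we get the same for each $Jz_k$, and then for $Ju=W+\sum D_ku\cdot Jz_k$.
\end{proof}

Let $L^{(\beta)}$ be obtained by applying $\p^\beta$ to the coefficients of $L$. Written out, the first assertion says that for $\alpha\neq0$
\begin{equation}\label{eqW}
LW^\alpha=-\sum_{0<|\beta|<|\alpha|/2}\binom\alpha\beta L^{(\beta)}W^{\alpha-\beta}+R^\alpha,\qquad R\equiv0 .
\end{equation}
The second assertion lets us return from $W$ to $Y$.

\begin{proposition}\label{Pclose}
Under $H_m$, if
\begin{equation}\label{K}
\|W\|_{j,d}\le(d/j)^{6s},\qquad0<d<b,
\end{equation}
for all $6s<j\le m$, then $H_{m+1}(b)$ holds.
\end{proposition}

\begin{proof}
Only the order $j=\lfloor3(m+1)/4\rfloor$ needs to be considered. For $|\gamma|\le n$ we have $\p^\gamma JY\equiv T_PW$, where the order of $P$ is at most some $N$ independent of the parameters. For large $m$ we have $j+N\le m$. So Proposition \ref{Pcalc}(a), (\ref{shift}) and (\ref{K}) give
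$$\|\p^\gamma JY\|_{j,d}\le C(d/m)^{6s-\sigma N},\qquad 0<d<b .$$
Use this with $d'$ in place of $d$, and apply Sobolev's inequality on balls of radius $d/m$. We get $|JY|_{j,d}\le C(d/m)^{6s-\sigma N-n}$. This is at most $(d/j)^{5s}$ if $s\ge\sigma N+n+1$ and $m$ is large.
\end{proof}

For fixed $j$ and any array $V$ we have $|V|_{j,d}=O(d^j)$. Thus, for any given $m_0$, both $H_{m_0}(b)$ and (\ref{K}) for $6s<j<m_0$ hold once $b$ is small. This starts both inductions.

\section{The Gevrey bound}

We prove Theorem \ref{T3}. Take $y=t=z-p$, with no $x$ variables. Then $W^\alpha=\p^\alpha u$ for $|\alpha|\ge2$. Suppose that $H_m(b)$ holds and that (\ref{K}) holds for $6s<j<m$. By Proposition \ref{Pclose}, it is enough to show that the finite number
$$\Theta=\max\Bigl\{1,\ \sup_{0<d<b}\ \max_{|\alpha|=m}\frac{\|\p^\alpha u\|_{(b-d)}}{M_m(d)}\Bigr\}$$
equals $1$. Fix $d$, and write $M=M_m(d)$ and $v_\alpha=\p^\alpha u$. We claim that for $|\alpha|=m$
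\begin{equation}\label{gev}
\begin{gathered}
Lv_\alpha=-\sum_{k,i,j}\alpha_k(\p_ka^{ij})\,\p_i\p_jv_{\alpha-\ee_k}+g_\alpha,\\
\|g_\alpha\|_{(b-d')}\le C_0\lambda^2\Theta M .
\end{gathered}
\end{equation}
Indeed, the other terms of (\ref{eqW}) with $|\beta|\le2$ contain derivatives of $u$ of orders between $m-2$ and $m$, with coefficients at most $C_0m^2$. They are covered by (\ref{M}). The term $R^\alpha$ contributes at most $CM/m$. For the terms with $|\beta|\ge3$, note that $\sum_{3\le j<m/2}|Jf|_j\le Cd^{3\sigma}$ for $f\in\cA$, provided $4s\ge3\sigma$. By (\ref{prod}) and (\ref{K}), they contribute at most
$$Cm^{3-3\sigma}d^{3\sigma}\lambda^{2\sigma}M\le Cb\lambda^2M .$$
This proves (\ref{gev}) for large $m_0$ and small $b$.

Since $a\ge0$, Oleinik's inequality \cite[Lemma 1.7.1]{OR} gives, near $p$ and for all smooth real $v$,
$$\Bigl|\sum_{i,j}(\p_ka^{ij})\p_i\p_jv\Bigr|^2\le C_0\sum_ia(\dd\p_iv,\dd\p_iv).$$
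Put $\mathcal E^2=\max_{|\alpha|=m}\int\chi^2a(\dd v_\alpha,\dd v_\alpha)$. Then $\|\chi Lv_\alpha\|\le C_0(m\mathcal E+\lambda^2\Theta M)$. Integrate the identity $L(v^2)=2vLv+2a(\dd v,\dd v)-(L1)v^2$ against $\chi^2$, with $v=v_\alpha$. We obtain
$$\mathcal E^2\le C_0(m\mathcal E+\lambda^2\Theta M)\,\Theta M,$$
so $\mathcal E\le C_0\lambda\Theta M$. By (\ref{sub}), $\|\chi v_\alpha\|_{H^{1/\sigma}}\le C_0\lambda\Theta M$.

Split $\chi v_\alpha$ at the frequency $\Lambda=(A^{1/2}\lambda)^\sigma$. The high frequencies have $L^2$ norm at most $C_0A^{-1/2}\Theta M$. For the low frequencies choose $k$ with $\alpha_k>0$, and write $\chi v_\alpha=\p_k(\chi v_{\alpha-\ee_k})-(\p_k\chi)v_{\alpha-\ee_k}$. Their norm is at most $C_0\Lambda M_{m-1}(d')\le C_0A^{-1/2}M$. Thus
$$\|v_\alpha\|_{(b-d)}\le C_0A^{-1/2}\Theta M .$$
For large $A$ this gives $\Theta\le\max(1,\Theta/2)$, so $\Theta=1$. Hence $H_m(b)$ holds for all $m$, and $u\in G^\sigma$ near $p$. \qed

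\section{The flat coefficients and the analytic bound}\label{ind}

We prove Theorem \ref{T2}, in the coordinates of Proposition \ref{Pcoord}. By that proposition and Theorem \ref{T3}, $u\in G^{\sigma_0}$ near $p$ for some $\sigma_0$. Gevrey classes are stable under composition and inversion of maps. So $Y$ and the $D_ku$ are $G^{\sigma_0}$ functions of $y$ near $\overline{\cU_\rho}$ when $\rho$ is small.

We now use the scheme with $\sigma=1$. Call $\alpha$ {\em tangential} if $\alpha'=0$, and put $|||v|||_{(b)}=\sum_{Q\in\cQ}\|Qv\|_{(b)}$. Let $K_j(b)$ be the statement that (\ref{K}) holds and that
\begin{equation}\label{Ktan}
|||W^\alpha|||_{(b-d)}\le M_j(d)\quad\text{for tangential }\alpha,\ |\alpha|=j,\ 0<d<b .
\end{equation}
This too remains true when $b$ is decreased. The domains will shrink slowly as the order grows:
$$b_m=\delta\bigl(1+(\log m)^{-1/2}\bigr)\in(\delta,2\delta),\qquad m\ge3 .$$
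We prove by induction the statement
$$I_m:\qquad H_m(b_m),\quad\text{and}\quad K_j(b_m)\text{ for }6s<j<m .$$
Given $m_0$, it holds for $3\le m\le m_0$ if $\delta$ is small. So let $m\ge m_0$, and assume $I_k$ for $3\le k\le m$.

The domains are star-shaped in $x$. Hence Propositions \ref{Pcoord} and \ref{Pcalc}(a) show that, under $H_k$,
\begin{equation}\label{coef}
|Jc_Q|_j+|JE_i|_j\le Cw_j,\qquad j\le2k/3 .
\end{equation}
In Steps 1 to 3 we take $b=b_m$.

\medskip
{\em Step 1: the flat coefficients are small.} We claim that each $E=E_i$ satisfies
\begin{equation}\label{small}
\sum_{0\le j<m/2}|JE|_{j,d}\le C(\delta/m)^{s-1},\qquad0<d<b_m .
\end{equation}
Let $k=\lceil\sqrt m\,\rceil$ and $d_*=b_k-b_m$, so that $d_*\ge c\delta/\sqrt{\log m}$. Put $h=d_*/A$ and
$$\eta_j(t)=\frac{h^j}{j!}\max_{|\alpha|=j}|\p_t^\alpha E(t)| .$$
By $H_k(b_k)$ and (\ref{coef}), we have $\eta_j\le B:=C\delta^{4s}$ on the ball $|t|<b_m$, for $4s\le j\le2k/3$. Call a point $t$ of this ball {\em $q$-good} if $\eta_j(t)\le2^{-q}B$ for all $j<q$. By flatness, the origin is $q$-good for every $q$.

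Let $q\in[4s,2k/3]$ be a power of $4$, and let $t$ be $q$-good. Let $\tilde t$ be a point of the ball with $\sum_i|\tilde t_i-t_i|\le h/8$. For $j<q/4$, Taylor's formula and $\binom ij\le2^i$ give
$$\frac{\eta_j(\tilde t)}B\le2^{-q}\sum_{i=j}^{q-1}\binom ij8^{j-i}+\binom qj8^{j-q}\le3\cdot2^{j-q}\le2^{-q/4}.$$
So $\tilde t$ is $q/4$-good.

Every point of the ball is reached from the origin in at most $C\sqrt{\log m}$ such moves. Start with the largest power of $4$ not exceeding $2k/3$. For large $m$ we have $(k/6)\,4^{-C\sqrt{\log m}}\ge m^{1/3}\ge4s$. So every point is $q$-good for some $q\ge m^{1/3}$. For $j\le m^{1/4}$ and large $m$, it follows that
$$|JE|_{j,d}\le(2\delta/d_*)^j\,2^{-m^{1/3}}B\le Bm^{-s}.$$
For $m^{1/4}<j<m/2$, the hypothesis $H_m(b_m)$ and (\ref{coef}) give $|JE|_{j,d}\le C\delta^{4s}m^{-s}$ directly. Summing over $j$ proves (\ref{small}).

\medskip
{\em Step 2: a crude bound for two more derivatives.} We claim that there is an $N$, depending only on $\sigma_0$, such that
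\begin{equation}\label{crude}
\|\p^\gamma W^\beta\|_{(b-d')}\le C\lambda^NM_j(d)
\end{equation}
for $|\gamma|\le2$ and tangential $\beta$ with $m/2<j=|\beta|\le m$.

First let $j<m$; here we allow $|\gamma|\le3$. Put $d''=d-2d/m$. Take an Ehrenpreis localizing function $\psi\in C_0^\infty(\cU_{b-d''})$, equal to $1$ on $\cU_{b-d'}$, with $|\p^\nu\psi|\le(Cm\lambda)^{|\nu|}$ for $|\nu|\le m$ \cite[Theorem 1.4.2]{HoI}. The Gevrey bounds and the definition of $W$ give $|\p^\nu W^\beta|\le C^mm^{2\sigma_0m}$ for $|\nu|\le m$. Since $\lambda\ge m$, for large $m$ we get
$$\|\psi W^\beta\|_{H^m}\le\lambda^{(2\sigma_0+3)m}.$$
Also $\|\psi W^\beta\|\le M_j(d'')\le CM_j(d)$, by $K_j$. Splitting at the frequency $\Lambda=\lambda^{2\sigma_0+4}$, we obtain
$$\|\psi W^\beta\|_{H^3}\le C\Lambda^3\bigl(M_j(d)+\lambda^{-m}\bigr)\le C\Lambda^3M_j(d),$$
because $M_j(d)\ge\lambda^{-6s}$.

For $j=m$, choose $i$ with $\beta_i>0$. Then $W^\beta=\p_iW^{\beta-\ee_i}$ up to a negligible term, and the previous case and (\ref{M}) apply. This proves (\ref{crude}), with $N=6\sigma_0+12$. We require $s\ge3N+2$.

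\medskip
{\em Step 3: tangential derivatives.} Let $\alpha$ be tangential, with $|\alpha|=m$. Suppose first that $d\ge\delta/m^2$, so that $\lambda\le m^3/\delta$. For tangential $\beta$, (\ref{split}) gives
$$L^{(\beta)}=\sum_Q(\p^\beta c_Q)Q+\sum_i(\p^\beta E_i)P_i .$$
We insert this into (\ref{eqW}), solve for $\cG W^\alpha$, and estimate on $\cU_{b-d'}$ by (\ref{prod}). By (\ref{coef}) and (\ref{Ktan}), the terms containing $\p^\beta c_Q$, $\beta\ne0$, contribute at most
$$C\sum_{j\ge1}w_j\,M_m(d)\le C\delta M_m(d).$$
By (\ref{small}) and (\ref{crude}), the terms containing $\p^\beta E_i$, including those with $\beta=0$, contribute at most
$$C(\delta/m)^{s-1}(m^3/\delta)^NM_m(d)\le Cm^{-1}M_m(d).$$
The term $R^\alpha$ has the same bound. Therefore
\begin{equation}\label{GW}
\|\cG W^\alpha\|_{(b-d')}\le C(\delta+m^{-1})M_m(d).
\end{equation}

The $x$-derivatives of $\chi$ are supported in $|x|\ge\rho$. Hence
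\begin{align*}
|[\cG,\chi]v|\le{}& C_0\lambda\bigl(|x|^r|\p_xv|+|x|^{2r}|\p_tv|+|x|^l|v|\bigr)\\
&+C_0\lambda^2|x|^{2r}|v| .
\end{align*}
Take $v=W^\alpha$, and choose $\ee_i+\ee_j\le\alpha$, so that $\p_i$ and $\p_j$ are $t$-derivatives. Up to negligible terms, we may replace $W^\alpha$ by $\p_iW^{\alpha-\ee_i}$ in the first line and by $\p_i\p_jW^{\alpha-\ee_i-\ee_j}$ in the second. The resulting expressions are controlled by the operators in $\cQ$. By (\ref{Ktan}) at orders $m-1$ and $m-2$,
$$\|[\cG,\chi]W^\alpha\|\le C_0\bigl(\lambda M_{m-1}(d')+\lambda^2M_{m-2}(d')\bigr)+Cm^{-1}M_m(d).$$
Now apply (\ref{max}) to $\chi W^\alpha$, and use (\ref{M}) and (\ref{GW}). We get
$$|||W^\alpha|||_{(b_m-d)}\le\bigl(C_0A^{-1}+Cm^{-1}+C\delta\bigr)M_m(d)\le M_m(d),$$
provided $A$ is large, then $m_0$ is large, and then $\delta$ is small.

It remains to treat $d<\delta/m^2$. For large $m$ we have $b_{m+1}\le b_m-\delta/m^2$, and $M_m$ is decreasing. So the bound just proved, taken at $\delta/m^2$, gives $|||W^\alpha|||_{(b_{m+1}-d)}\le M_m(d)$. Thus (\ref{Ktan}) holds for $j=m$, $b=b_{m+1}$ and all $d$.

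\medskip
{\em Step 4: the other derivatives.} Let now $b=b_{m+1}$. We prove
\begin{equation}\label{all}
\eps^{|\alpha'|}\|W^\alpha\|_{(b-d)}\le M_m(d),\qquad|\alpha|=m,\quad0<d<b,
\end{equation}
by induction on $|\alpha'|$. The case $\alpha'=0$ is Step 3. Otherwise write $\alpha=\beta+\gamma$, with $|\gamma|=2$ and $|\beta'|<|\alpha'|$. By (G1), the operator $L+\Delta_t$ is elliptic near $0$. The usual interior estimate gives
\begin{multline*}
\|\p^\gamma W^\beta\|_{(b-d)}\le C_0\bigl(\|LW^\beta\|_{(b-d')}\\
+\|\Delta_tW^\beta\|_{(b-d')}+\lambda^2\|W^\beta\|_{(b-d')}\bigr).
\end{multline*}
Up to negligible terms, $\p^\gamma W^\beta$ is $W^\alpha$, and $\Delta_tW^\beta$ is a sum of entries of order $m$ for which (\ref{all}) is already known. The last term is bounded by $K_{m-2}$ and (\ref{M}). For $LW^\beta$ we use (\ref{eqW}), Proposition \ref{Pcalc}(a) and (\ref{shift}). Only norms $\|W\|_j$ with $j<m$ occur, so
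$$\eps^{|\beta'|}\|LW^\beta\|_{(b-d')}\le C(\delta+m^{-1})M_m(d).$$
Altogether,
$$\eps^{|\alpha'|}\|W^\alpha\|_{(b-d)}\le\bigl(C_0\eps+Cm^{-1}+C\delta\bigr)M_m(d).$$
This proves (\ref{all}) if $\eps$ is small, then $m_0$ is large, and then $\delta$ is small.

\medskip
We have proved $K_m(b_{m+1})$, and Proposition \ref{Pclose} gives $H_{m+1}(b_{m+1})$. This is $I_{m+1}$. Hence $H_m(\delta)$ holds for all $m$, so $z$ and $u$ are real analytic functions of $y$ near $0$. Since $y\mapsto z$ is a diffeomorphism, $u$ is a real analytic function of $z$ near $p$. \qed

\section{Returning to the plane}\label{plane}

We first check that $r$ and $l$ are well defined. This is clear where $a$ is definite, so let $k(p)=0$ and center the coordinates at $p$. Let $(\tilde x,\tilde t)$ be another choice, giving coefficients $\tilde k$ and $\tilde g$. The field $a(\dd\tilde x,\cdot)$ is a non-zero multiple of $\p_x+ck\p_t$, with $c$ smooth. Its integral curve through $p$ therefore satisfies $t=O(x^{2r+1})$. Comparing determinants shows that $\tilde k$ is a positive multiple of $k$. Since $\p_x\tilde t=-ck\,\p_t\tilde t$, applying $L-L1$ to $\tilde t$ shows that $\tilde g$ is a non-zero multiple of $g$, up to $O(k+|\p_xk|)$. So $r$ and $l$ are unchanged.

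\begin{proof}[Proof of Theorem \ref{T1}]
Center the coordinates of (\ref{normal}) at $p$, and write $r=r(p)$ and $l=l(p)$. Near $p$ we have $\p_x^{2r}k\ge c>0$. So every segment of small length $\eta$ in the $x$ direction contains a point where $\sqrt k\ge c'\eta^r$. Also $\sqrt k$ is locally Lipschitz, because $k\ge0$. Moving in $x$, then in $t$, and then in $x$ again, we see that the subunit ball of $a$ of radius $C\eta$ about any point near $p$ contains the Euclidean ball of radius $\eta^{r+1}$. By the theorem of Fefferman and Phong \cite{FP}, this inclusion implies (\ref{sub}) with $\sigma=r+1$. Theorem \ref{T3} gives $u\in G^{r+1}$ near $p$. In particular $u$ is analytic near $p$ if $r=0$.

Now let $r\ge1$, and suppose that $p$ is not a strict local maximum of $r+l$. Both indices are upper semicontinuous and integer valued. Hence there are points $p_i\to p$, $p_i\ne p$, with $r(p_i)=r$ and $l(p_i)=l$. They lie in the set $\p_x^{2r-1}k=0$, which near $p$ is a smooth graph $x=\gamma(t)$. The functions
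$$\p_x^jk(\gamma(t),t)\quad(j<2r),\qquad\p_x^jg(\gamma(t),t)\quad(j<l)$$
have a non-isolated zero at $t=0$, so they are flat there. Put $\tilde x=x-\gamma(t)$. Up to terms flat at $p$, we then have $k=\tilde x^{2r}k_*$ and $g=\tilde x^lg_*$. Here $k_*(p)>0$, and $g_*(p)\ne0$ if $l<r-1$. In the coordinates $(\tilde x,t)$, the coefficients of $\p_t^2$, $\p_{\tilde x}\p_t$ and $\p_t$ in $L$ are $ek$, $-2e\gamma'k$ and $eg$. So Theorem \ref{T2} applies, and $u$ is analytic near $p$.

Finally, any function on $\Omega$ has at most countably many strict local maxima, since each is the unique maximum point in some rational disc.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The linearization of (\ref{sos}) has the form $L=\sum X_j^2+\sum c_jX_j+c$, and $a$ vanishes nowhere. In the coordinates of (\ref{normal}), centered at $p$, write $X_j=\alpha_j\p_x+\beta_j\p_t$. Then
$$\sum\alpha_jX_j=e\,\p_x,\qquad ek=\sum\beta_j^2,\qquad eg=\sum(X_j\beta_j+c_j\beta_j).$$
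Thus $r=r(p)=\min_j\operatorname{ord}_p\beta_j$, and $l(p)=r-1$.

The $X_j$ generate the same module as $\p_x$ and the $\beta_j\p_t$. If $r<\infty$, the brackets $(\operatorname{ad}\p_x)^r(\beta_j\p_t)$ show that the step at $p$ is at most $r+1$. Conversely, let $N\le r$ be finite, and give $x$ weight $1$ and $t$ weight $N+1$. Each $X_j$ lowers weights by at most one. So brackets of length at most $N$ annihilate $t$ at $p$, and the step exceeds $N$. Hence $r$ is finite and the step equals $r+1$. Since $r+l=2r-1$, Theorem \ref{T1} gives the result.
\end{proof}

\section{Remarks on sharpness}\label{sharp}

The following examples are in the manner of Baouendi and Goulaouic \cite{BG} and M\'etivier \cite{Me}. Fix $r\ge1$. Let $\phi>0$ be the ground state of $-\phi''+x^{2r}\phi=\mu\phi$; it is a Schwartz function, and $\mu>0$. Put
$$P=\p_x^2+x^{2r}\p_t^2,\qquad Z=x\p_x+(r+1)t\p_t,$$
$$u(x,t)=\int_0^\infty\sin(\zeta^{r+1}t)\,\phi(\zeta x)\,\omega(\zeta)\,\frac{d\zeta}\zeta .$$
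On the kernel $\sin(\zeta^{r+1}t)\phi(\zeta x)$, the operator $P$ acts as $-\mu\zeta^2$, and $Z$ acts as $\zeta\p_\zeta$. For both choices of $\omega$ below, $u$ is smooth, and for odd $j$
$$|\p_t^ju(0,0)|=\phi(0)\int_0^\infty\zeta^{N-1}\omega(\zeta)\,d\zeta,\qquad N=(r+1)j .$$

First, let $\omega$ be the modified Bessel function $K_0$, which satisfies $(\zeta\p_\zeta)^2K_0=\zeta^2K_0$. Then $(P+\mu Z^2)u=0$. This sum of squares is elliptic off the origin and has step $r+1$ there. The last integral equals $2^{N-2}\Gamma(N/2)^2$, so $u\notin G^\sigma$ near $0$ for $\sigma<r+1$. Thus the exceptional points cannot be dispensed with, and the Gevrey exponent of Theorem \ref{T1} is optimal for every $r$.

Secondly, let $\omega=e^{-\zeta^2/2}$ and $r\ge2$. Then $(P+\mu Z)u=0$. The integral equals $2^{N/2-1}\Gamma(N/2)$, so $u$ is not analytic at $0$. Here the index $r$ is constant on the line $x=0$, while $l$ equals $r-1$ at the origin and $0$ on the rest of the line. So $r+l$ cannot be replaced by $r$ in Theorem \ref{T1}.

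Thirdly, countability of the singular set is special to the plane. For $x_2<1$, the real part of
$$\int_0^\infty e^{(it-x_1^2/2)\zeta^2+(x_2-1)\zeta}\,d\zeta$$
is a smooth solution of $(\p_{x_1}^2+\p_{x_2}^2+x_1^2\p_t^2)u=0$, the equation of \cite{BG}. It is analytic at no point of the half-line $x_1=t=0$.

Finally, in Theorem \ref{T1} the value of $r+l$ at an accumulation point of singular points exceeds its value at all nearby points. So the $j$-th derived set of the singular set lies in $\{r+l\ge j+1\}$, and it misses any given compact subset of $\Omega$ when $j$ is large. In particular the singular set is discrete when $r\le1$ everywhere. We leave open whether it can have accumulation points for larger $r$.

\end{document}
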